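\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}

\title[Kronecker sequences in curved sets]{A zero-one law for the discrepancy of Kronecker sequences in curved sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq2$, let $\Omega\subset\T^d$ be a ball, or any set of finite perimeter with a curved piece of boundary, and let $D_N$ be the discrepancy of $(x+n\alpha)_{n\leq N}$ with respect to $\Omega$. We prove that for every $x$ and every increasing $\varphi$, the bound $D_N=O(N^{\frac{d-1}{2d}}\varphi(\log N))$ holds for almost all or almost no $\alpha$ according as $\sum_n\varphi(n)^{-\frac{2d}{d+1}}$ converges or diverges. For smooth convex bodies of positive curvature we find the large deviation asymptotics of $|D_N|$, which answers a question of Dolgopyat and Fayad for these sets. We also prove the almost sure bound $N^{\frac{d-1}{d+2}+\eps}$, uniformly in $x$, whenever $\partial\Omega$ has finite upper Minkowski content. In the plane this gives the optimal exponent $\frac14$.
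\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq2$ be an integer and let $\T^d=\R^d/\Z^d$. For a Borel set $\Omega\subset\T^d$ of measure $|\Omega|$ and $\alpha,x\in\T^d$, put
\[
D_N(\Omega,\alpha,x):=\sum_{n=1}^N\one_\Omega(x+n\alpha)-N|\Omega|.
\]
For boxes, the almost sure size of this discrepancy is given by a classical theorem of Beck, whose one-dimensional case is due to Khintchine.

\begin{thm}[\cite{Beck}]\label{thm:beck}
Let $\varphi$ be positive and increasing. The supremum of $|D_N(\Omega,\alpha,0)|$ over all axis-parallel boxes $\Omega$ is $O((\log N)^d\varphi(\log\log N))$ for almost every $\alpha$ if and only if $\sum_n\varphi(n)^{-1}<\infty$.
\end{thm}

One would like a criterion of the same precision for a ball or another curved set. Here the discrepancy is much larger. Set
\[
a_N:=N^{\frac{d-1}{2d}}\qquad\text{and}\qquad p:=\frac{2d}{d+1}\in(1,2).
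\]
Dolgopyat and Fayad showed that $a_N$ is its size at a single large time.

\begin{thm}[{\cite[Theorem 2]{DF14}}]\label{thm:DF}
Let $\Omega$ be a strictly convex analytic body. Let $(\alpha,x)$ be uniformly distributed in $\T^{2d}$, and let $r$ be independent and uniform in a compact interval of positive numbers for which $r\Omega$ fits in the unit cube. Then $r^{-(d-1)/2}D_N(r\Omega,\alpha,x)/a_N$ converges in distribution.
\end{thm}

The known almost sure bounds are larger than $a_N$ by a power of $N$. Inequalities of Erd\H os--Tur\'an type give $N^{\frac{d-1}{d}+\eps}$ for sets satisfying \eqref{eq:mink} below \cite{CGT}. For balls they give $N^{\frac{d-1}{d+1}+\eps}$; see \cite[Section 2.2]{BG} for the current record. Both bounds are uniform over large families of sets. For a single set and almost every pair $(\alpha,x)$ one has $N^{\frac12+\eps}$, as for any square integrable observable \cite{BBH}. The mean square of the discrepancy over balls is studied in \cite{BG}.

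We say that $\Omega$ has \emph{finite perimeter} if $|\Omega\triangle(\Omega+h)|\ll|h|$ for $h\in\R^d$. We call $\Omega$ \emph{curved} if, inside some open ball and in suitable orthonormal coordinates, it agrees up to a null set with the region below the graph of a $C^2$ function, where the graph passes through the centre of the ball and the Hessian is nonsingular. Every nonempty open set with $C^2$ boundary and closure in $(0,1)^d$ has both properties: consider a boundary point farthest from the origin. Our main theorem determines the almost sure growth for all such sets.

\begin{thm}\label{thm:main}
Let $\Omega\subset\T^d$ be a curved set of finite perimeter, let $x\in\T^d$, and let $\varphi:[0,\infty)\to[1,\infty)$ be increasing. Then for almost every $\alpha\in\T^d$,
\begin{equation}\label{eq:main}
\limsup_{N\to\infty}\frac{|D_N(\Omega,\alpha,x)|}{a_N\,\varphi(\log N)}=
\begin{cases}
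0&\text{if }\ \sum_n\varphi(n)^{-p}<\infty,\\[3pt]
\infty&\text{if }\ \sum_n\varphi(n)^{-p}=\infty.
\end{cases}
\end{equation}
The convergence case holds for every set of finite perimeter.
\end{thm}

For instance, the discrepancy of a disc is almost surely $O(N^{1/4}(\log N)^{3/4}(\log\log N)^s)$ when $s>\frac34$, and almost surely not when $s=\frac34$.

In \cite[Question 17]{DF15}, Dolgopyat and Fayad ask for the large deviations that accompany Theorem \ref{thm:DF}, with all variables random or with some of them fixed. We prove the following.

\begin{thm}\label{thm:LD}
\textup{(i)} Let $\Omega$ be a curved set of finite perimeter. There is $C>0$ such that, uniformly in $x\in\T^d$, $N\geq1$ and $Ca_N\leq b\leq N/C$,
\[
\Leb\{\alpha:|D_N(\Omega,\alpha,x)|>b\}\asymp(a_N/b)^p.
\]
\textup{(ii)} Let $\Omega\subset(0,1)^d$ be a convex body with $C^\infty$ boundary of positive Gaussian curvature. There is $c_\Omega\in(0,\infty)$ such that, as $b/a_N\to\infty$ and $b/N\to0$,
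\[
\Leb\{(\alpha,x):|D_N(\Omega,\alpha,x)|>b\}\sim c_\Omega\,(a_N/b)^p.
\]
\end{thm}

Our last result treats all translates of $\Omega$ at once.

\begin{thm}\label{thm:unif}
Suppose that
\begin{equation}\label{eq:mink}
|\{y\in\T^d:\operatorname{dist}(y,\partial\Omega)<\delta\}|\ll\delta\qquad(\delta>0).
\end{equation}
Then for almost every $\alpha$ and every $\eps>0$,
\[
\sup_{x\in\T^d}|D_N(\Omega,\alpha,x)|\ll_{\alpha,\eps}N^{\frac{d-1}{d+2}+\eps}.
\]
\end{thm}

\begin{remark}
Condition \eqref{eq:mink} holds for all convex bodies and for all planar domains bounded by finitely many rectifiable curves. When $d=2$ the exponent in Theorem \ref{thm:unif} is $\frac14$, which is optimal by Theorem \ref{thm:main}. The uniform bounds quoted above have exponent $\frac13$ for discs and $\frac12$ in general.
\end{remark}

\begin{remark}
We do not claim that Theorem \ref{thm:unif} is sharp for $d\geq3$. Also, our exceptional null sets depend on $\Omega$. Thus we do not treat the supremum over balls of all radii, which is the subject of \cite[Question 9]{DF15}.
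\end{remark}

\subsection{The decomposition into rational lines}

As in \cite{DF14}, we group the frequencies of $\one_\Omega$ according to the line $\Z v$ on which they lie. The contribution of a line depends only on $v\cdot\alpha$, so the contributions are pairwise independent. This fact is classical in the metric theory of linear forms \cite{Spr}. We show that their tail probabilities add up to about $(a_N/b)^p$. A truncation familiar from sums of heavy-tailed variables \cite{Heyde} then shows that a large deviation is caused by a single line.

For the divergence case we keep only some of the lines at each time, and only some of the times, so that no line is used twice. The device of passing to sub-events of comparable measure, and to a set of times on which the series still diverges, also appears in \cite{SY}.

The main difficulty is in the convergence case. There we must control all times $n\leq N$, and the Rademacher--Menshov inequality loses a factor $\log N$, which exceeds the critical factor $(\log N)^{1/p}$. For the decisive frequencies we therefore apply it only on a grid of $(\log N)^{O(1)}$ times. Between grid points we use a bound that is uniform in the starting point (Proposition \ref{prop:unif}). It combines Nikol'skii's inequality on Bohr sets with a fourth moment computation in the spirit of Rogers \cite{Rogers}. The same bound gives Theorem \ref{thm:unif}.

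\subsection{Notation and conventions}

Monotonicity is meant in the weak sense. Implied constants may depend on $d$, $\Omega$, $\eps$ and fixed cutoff functions, but never on $x$. We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, $\tau$ for the divisor function, and $\gcd(k)$ for the greatest common divisor of the coordinates of $k\in\Z^d$. Unless stated otherwise, $\PP$ and $\E$ refer to a uniformly distributed $\alpha\in\T^d$.

The letter $v$ runs over the primitive vectors of $\Z^d$ whose first nonzero coordinate is positive, and $G$ runs over $1,2,4,\dots$. For $u\in L^2(\T^d)$ of mean zero, $u_v$ is the part of its Fourier series with $k\in\Z v$, and $u^G$ is the part with $G\leq\gcd(k)<2G$. For $v\neq v'$, the pair $(v\cdot\alpha,v'\cdot\alpha)$ is uniformly distributed in $\T^2$.

Let $K_n(\theta)=\sum_{m=1}^ne(m\theta)$, so that $|K_n(\theta)|\leq\min(n,\|\theta\|^{-1})$. Put
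\[
S_nu(\alpha):=\sum_{m=1}^nu(m\alpha)=\sum_k\widehat u(k)K_n(k\cdot\alpha),\qquad
U_\ell u(\alpha):=\sup_{y\in\T^d}\max_{n\leq\ell}\Bigl|\sum_{m=1}^nu(y+m\alpha)\Bigr|.
\]
For a trigonometric polynomial $u$ of mean zero, the triangle inequality gives
\begin{equation}\label{eq:trivial}
\E\,U_\ell u\ll\log(2\ell)\,\|\widehat u\|_1.
\end{equation}
Finally, we write
\[
f(y):=\one_\Omega(x+y)-|\Omega|,\qquad \rho_N(b):=(a_N/b)^p=N^{p-1}b^{-p}.
\]
Thus $D_N(\Omega,\alpha,x)=S_Nf(\alpha)$, and $|\widehat f|$ does not depend on $x$.

\section{Measure estimates for the contributions of single lines}\label{sec:lines}

In this section $\Omega$ has finite perimeter. By Parseval's identity, $\sum_k|\widehat f(k)|^2|e(k\cdot h)-1|^2\ll|h|$. Averaging over $|h|\leq1/M$ gives
\begin{equation}\label{eq:besov}
\sum_{|k|\geq M}|\widehat f(k)|^2\ll M^{-1}\qquad(M>0).
\end{equation}
The Cauchy--Schwarz inequality on dyadic ranges of $|k|$, respectively $|v|$, then gives
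\begin{equation}\label{eq:l1}
\sum_{|k|\leq M}|\widehat f(k)|\ll M^{\frac{d-1}2},\qquad
\sum_{|v|\leq V}\ \sum_{G\leq|j|<2G}|\widehat f(jv)|\ll V^{\frac{d-1}2},
\end{equation}
uniformly in $G$. We call a real function $u$ \emph{dominated} if $|\widehat u|\leq|\widehat f|$.

\begin{prop}\label{prop:lines}
\textup{(i)} For every dominated $u$ and all $N\geq1$, $b>0$,
\[
\sum_v\PP\Bigl(\max_{n\leq N}|S_nu_v|>b\Bigr)\ll\rho_N(b).
\]
\textup{(ii)} If $\Omega$ is curved, there is $c>0$ with the following property. For each real $M\geq1/c$ there is a set $\mathcal V_M$ of at least $cM^d$ vectors $v$ with $cM\leq|v|\leq3M$, such that
\[
\PP\bigl(|S_Nf_v|>cNM^{-\frac{d+1}2}\bigr)\geq c/N\qquad(v\in\mathcal V_M,\ N\geq1/c).
\]
\end{prop}

\subsection{The upper bound}

Since $x$ is fixed, frequencies on the same line do not give orthogonal contributions. The first lemma bounds the resulting loss.

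\begin{lem}\label{lem:RM}
If $u=u^G$ and $0\leq n_0<\dots<n_h\leq N$ with $h\geq1$, then
\[
\Bigl\|\max_{i\leq h}|S_{n_i}u-S_{n_0}u|\Bigr\|_2\ll\log(2h)\,G^{1/4}N^{1/2}\|u\|_2.
\]
\end{lem}

\begin{proof}
By the binary decomposition of Rademacher and Menshov, it suffices to show that for any disjoint intervals $I\subset[1,N]$,
\begin{equation}\label{eq:disjoint}
\sum_I\E\Bigl|\sum_{n\in I}u(n\alpha)\Bigr|^2\ll G^{1/2}N\|u\|_2^2.
\end{equation}
Different half-lines of frequencies give orthogonal contributions. So we may assume that $u(y)=\sum_{G\leq j<2G}c_je(jv\cdot y)$. Let $\Delta(m)$ be the number of divisors of $m$ in $[G,2G)$. By the Cauchy--Schwarz inequality, the left side of \eqref{eq:disjoint} equals
\[
\sum_I\sum_m\Bigl|\sum_{jn=m,\ n\in I}c_j\Bigr|^2\leq\sum_j|c_j|^2\sum_{n\leq N}\Delta(jn).
\]
The last sum over $n$ is at most $\sum_{G\leq j'<2G}N\gcd(j,j')/j'\leq2N\tau(j)\ll NG^{1/2}$.
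\end{proof}

Fix $q_0:=(1+p)/2\in(1,p)$.

\begin{lem}\label{lem:moments}
There are numbers $B_v\geq\|f_v\|_2$ with $\sum_{|v|\geq V}B_v^2\ll V^{-1}$ for all $V>0$, such that for every dominated $u$,
\[
\Bigl\|\max_{n\leq N}|S_nu_v|\Bigr\|_q\ll N^{1-1/q}B_v\qquad(q\in\{q_0,2,3\}).
\]
\end{lem}

\begin{proof}
Let $Z=\max_{n\leq N}|S_nu_v^G|$. For $1<q\leq\infty$ and $t>0$, the $L^q(\T)$ norm of $\min(t,\|\theta\|^{-1})$ is $O_q(t^{1-1/q})$. As $u_v^G$ has at most $2G$ frequencies,
\begin{equation}\label{eq:crude}
\|Z\|_q\ll_qN^{1-1/q}G^{1/2}\|f_v^G\|_2.
\end{equation}
For $q=2$ we can do better. Apply Lemma \ref{lem:RM} to the multiples of $\lceil N/G\rceil$ in $[0,N]$. The remaining sums have length at most $N/G$, and we bound them as in \eqref{eq:crude} with $N/G$ in place of $N$. This gives
\[
\|Z\|_2\ll(G^{1/4}\log(2G)+1)N^{1/2}\|f_v^G\|_2\ll G^{1/3}N^{1/2}\|f_v^G\|_2.
\]
By H\"older's inequality there is $\kappa\in(0,\frac16]$ such that \eqref{eq:crude} holds with $G^{1/2-\kappa}$ in place of $G^{1/2}$ for $q\in\{q_0,2,3\}$. Put $B_v=\sum_GG^{1/2-\kappa}\|f_v^G\|_2$. Minkowski's inequality and \eqref{eq:besov} give
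\[
\Bigl(\sum_{|v|\geq V}B_v^2\Bigr)^{1/2}\ll\sum_GG^{1/2-\kappa}(GV)^{-1/2}\ll V^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}(i)]
Let $\sigma_0=d-q_0(d+1)/2>0$. H\"older's inequality on dyadic ranges gives $\sum_{|v|\leq t}B_v^{q_0}\ll t^{\sigma_0}$. Put $V=(N/b)^{2/(d+1)}$, so that $\rho_N(b)=V^d/N$. We use Markov's inequality with exponent $q_0$ for short $v$ and with exponent $2$ for long $v$. For $0<\delta\leq1$ this gives
\begin{equation}\label{eq:tails}
\begin{split}
\sum_{|v|\leq\delta V\text{ or }|v|\geq V/\delta}\PP\Bigl(\max_{n\leq N}|S_nu_v|>b\Bigr)
&\ll\frac{N^{q_0-1}(\delta V)^{\sigma_0}}{b^{q_0}}+\frac{N\delta}{b^2V}\\
&=(\delta^{\sigma_0}+\delta)\rho_N(b).
\end{split}
\end{equation}
Now take $\delta=1$.
\end{proof}

\subsection{The lower bound}

Curvature is used only through the next lemma.

\begin{lem}\label{lem:curved}
If $\Omega$ is curved, then $\sum_{M\leq|k|\leq3M}|\widehat f(k)|\gg M^{\frac{d-1}2}$ for all large $M$.
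\end{lem}

\begin{proof}
View $\Omega$ as a periodic subset of $\R^d$. On the curved piece of boundary the Gauss map is a local diffeomorphism. So there is a set $\Theta$ of unit vectors of positive measure such that each $\theta\in\Theta$ is the outer normal at a point $y_\theta$, near which $\Omega$ is given, up to a null set, by
\[
\{y_\theta+z+t\theta:\ z\perp\theta,\ t<Q_\theta(z)+o(|z|^2)\}.
\]
Here the quadratic forms $Q_\theta$ are uniformly bounded.

Choose a nonzero Schwartz function $\psi_1$ on $\R$ with $\widehat\psi_1\geq0$ supported in $[1,2]$. Its primitive $\Psi(t)=\int_{-\infty}^t\psi_1$ is bounded and continuous, and $\Psi(0)=\int\widehat\psi_1(s)(2\pi is)^{-1}ds\neq0$. Choose a radial Schwartz function $\psi_2$ on $\R^{d-1}$ with integral $1$ and compactly supported Fourier transform. After rescaling $\psi_2$ to concentrate it near $0$, we have $|\int_{\theta^\perp}\Psi(Q_\theta(z))\psi_2(z)\,dz|\geq|\Psi(0)|/2$ for all $\theta\in\Theta$. By dominated convergence, as $M\to\infty$,
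\[
I_M(\theta):=\int_{\theta^\perp}\!\int_\R\one_\Omega\Bigl(y_\theta+\frac z{\sqrt M}+\frac{t\theta}M\Bigr)\psi_1(t)\psi_2(z)\,dt\,dz
\longrightarrow\int_{\theta^\perp}\Psi(Q_\theta(z))\psi_2(z)\,dz.
\]
On the other hand, expanding $\one_\Omega$ in a Fourier series shows that $|I_M(\theta)|\ll\sum|\widehat f(k)|$, summed over those $k$ with $M\leq|k\cdot\theta|\leq2M$ and $|k-(k\cdot\theta)\theta|\ll\sqrt M$. For large $M$ these $k$ satisfy $M\leq|k|\leq3M$, and each of them occurs for a set of $\theta$ of measure $O(M^{-(d-1)/2})$. Integrate over $\Theta$ and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}(ii)]
Put $\lambda=M^{-(d+1)/2}$ and let $J$ be large. From the sum in Lemma \ref{lem:curved} discard the $k=jv$ for which
\[
|j|>J,\qquad\text{or}\qquad B_v>J^2\lambda,\qquad\text{or}\qquad|\widehat f(k)|<\lambda/J.
\]
The first condition removes $O(M^d/J)$ frequencies. The others have $|v|\geq M/J$, so by Lemma \ref{lem:moments} the second condition removes $O(M^d/J^2)$ more. By \eqref{eq:besov} and the Cauchy--Schwarz inequality, all discarded terms together contribute $O(J^{-1/2}M^{(d-1)/2})$. Fix $J$ so that at least half of the sum remains. By the same two facts, $\gg M^d$ frequencies remain, and they lie on $\gg M^d$ lines. Let $\mathcal V_M$ be the set of the corresponding $v$.

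Fix $v\in\mathcal V_M$, and write $c_j=\widehat f(jv)$ and $X=S_Nf_v$. Then $B_v\ll\lambda$, and $|c_g|\geq\lambda/J$ for some $1\leq g\leq J$. We claim that for large $N$,
\begin{equation}\label{eq:L2lower}
\E X^2\gg N\lambda^2.
\end{equation}
For $1\leq m\leq N$, the coefficient of $e(mv\cdot\alpha)$ in $X$ is $\beta(m)=\sum_{j\mid m}c_j$. We test it against $T(m)=\sum_{s\leq L}\mu(s)e(m/(gs))$, where $\mu$ is the M\"obius function. Summing geometric series, we obtain
\begin{align*}
\frac1N\sum_{m\leq N}\beta(m)T(m)
&=\sum_{j\leq N}c_j\Bigl(\frac1j\sum_{s\leq L,\ gs\mid j}\mu(s)+O\Bigl(\frac{L^2}N\Bigr)\Bigr)\\
&=\frac{c_g}g+O\bigl((L^{-1/4}+L^2N^{-1/2})\lambda\bigr).
\end{align*}
Indeed, the sum over $s$ equals $\one_{j=g}$ for $j\leq gL$ and is always at most $\tau(j)$ in absolute value, while $\sum_{j>L}\tau(j)^2j^{-2}\ll L^{-1/2}$ and $\sum_j|c_j|^2\ll\lambda^2$. Choose a large constant $L$ and then take $N$ large. Since $|T|\leq L$, we get $\sum_{m\leq N}|\beta(m)|^2\gg N\lambda^2$, which proves \eqref{eq:L2lower}.

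By Lemma \ref{lem:moments}, for $\eta>0$,
\[
\E X^2\one_{|X|\leq\eta N\lambda}\leq(\eta N\lambda)^{2-q_0}\E|X|^{q_0}\ll\eta^{2-q_0}N\lambda^2.
\]
For a small fixed $\eta$, \eqref{eq:L2lower} and H\"older's inequality therefore give
\[
N\lambda^2\ll\|X\|_3^2\,\PP(|X|>\eta N\lambda)^{1/3}\ll N^{4/3}\lambda^2\,\PP(|X|>\eta N\lambda)^{1/3}.
\]
Hence $\PP(|X|>\eta N\lambda)\gg1/N$.
\end{proof}

\subsection{Comparison with the largest contribution}

For a given $N$ write $X_v=S_Nf_v$. These variables are real, centred and pairwise independent, and $\sum_vX_v=S_Nf$ in $L^2$. We will use two consequences of Proposition \ref{prop:lines}(i), obtained by integrating the tail bound and using $1<p<2$:
\begin{equation}\label{eq:trunc}
\sum_v\E X_v^2\one_{|X_v|\leq t}\ll t^2\rho_N(t),\qquad
\sum_v\E|X_v|\one_{|X_v|>t}\ll t\rho_N(t).
\end{equation}

\begin{lem}\label{lem:jump}
Let $\gamma=(2-p)/4$. For all $b>0$,
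\[
\PP\Bigl(\bigl||S_Nf|-\sup_v|X_v|\bigr|>b\Bigr)\ll\rho_N(b)^{1+\gamma}.
\]
\end{lem}

\begin{proof}
We may assume that $\rho:=\rho_N(b)<1$. Put $\eta=\rho^{1/4}/2$ and $Y=\sum_vX_v\one_{|X_v|\leq\eta b}$. On the event in question, either two of the $|X_v|$ exceed $\eta b$, or $|Y|>b/2$. The first alternative has probability $O(\eta^{-2p}\rho^2)$, by pairwise independence. By \eqref{eq:trunc}, we have $\operatorname{Var}Y\ll b^2\eta^{2-p}\rho$ and $|\E Y|\ll b\eta^{1-p}\rho$. So the total probability is $O(\eta^{-2p}\rho^2+\eta^{2-p}\rho)=O(\rho^{1+\gamma})$.
\end{proof}

\section{Preparations: a bound uniform in the starting point}\label{sec:unif}

Let $M\geq2$, and let $u$ be a real trigonometric polynomial with spectrum in $0<|k|\leq M$. We define
\[
T(u):=\sum_k\tau(\gcd(k))|\widehat u(k)|^2,\qquad
W_u(H):=\sum_{\mathbf n}\sum_{\mathbf k}\prod_{i=1}^4|\widehat u(k_i)|.
\]
Here $\mathbf n$ runs over the nonzero classes in $\Z^4/\Z(1,1,1,1)$ with $\operatorname{diam}\mathbf n:=\max_{i,j}|n_i-n_j|\leq H$. The inner sum is over quadruples $\mathbf k=(k_1,\dots,k_4)$ of nonzero vectors, \emph{not all parallel}, such that $\sum_ik_i=\sum_in_ik_i=0$.

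\begin{prop}\label{prop:unif}
If $\ell\geq2$ is a power of two, then $\E\,U_\ell u\ll M^{d/4}\mathcal E^{1/4}\log\ell$, where
\[
\mathcal E:=\|u\|_4^4+(M+\ell\log M)\,T(u)^2+\sum_{r\geq0}8^{-r}W_u(2^r\ell).
\]
\end{prop}

\subsection{Proof of Proposition \ref*{prop:unif}}

Fix an even smooth function $w:\R\to[0,1]$ which is supported in $[-\frac14,\frac14]$ and equals $1$ on $[-\frac18,\frac18]$. For $H\geq1$ put $w_H(\theta)=w(H\|\theta\|)$, so that $Hw_H(\theta)=\sum_n\widehat w(n/H)e(n\theta)$. Define the real polynomial
\[
P_H(y):=\sum_k\widehat u(k)\,Hw_H(k\cdot\alpha)\,e(k\cdot y).
\]
Its norms are taken in the variable $y$, so they are functions of $\alpha$.

\subsubsection*{Reduction to smooth sums}
Let $n\leq\ell$. Multiply $K_n$ by the partition of unity
\[
1=(1-w_2)+\sum_{H=1,2,4,\dots,\ell/2}(w_{2H}-w_{4H})+w_{2\ell}.
\]
Since $w_H=1$ on the support of $w_{2H}$, this gives $K_n=m_0+\sum_{H=1,2,4,\dots,\ell}m_Hw_H$, where $m_0,m_1,m_2,m_4,\dots,m_\ell$ are the successive products. We have $\|\widehat m_0\|_1\ll1$ and $\|\widehat m_H\|_1\ll H$. For $H=\ell$ this follows from $\|\widehat K_n\|_1=n$. For $H<\ell$, use $K_n(\theta)=e(\theta)(e(n\theta)-1)/(e(\theta)-1)$ and note that $(w_{2H}-w_{4H})/(e(\theta)-1)$ has support of measure $O(1/H)$ and $j$-th derivative $O_j(H^{1+j})$. The case of $m_0$ is the same.

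Multiplying the $k$-th coefficient of a polynomial by $m(k\cdot\alpha)$ produces a combination of its translates with coefficients $\widehat m$. Hence
\begin{equation}\label{eq:smooth}
U_\ell u\ll\|u\|_\infty+\sum_{H=1,2,4,\dots,\ell}\|P_H\|_\infty.
\end{equation}

If the square of a polynomial $P$ has at most $s$ frequencies, then $\|P^2\|_\infty\leq s^{1/2}\|P^2\|_2$, that is, $\|P\|_\infty\leq s^{1/4}\|P\|_4$. In particular $\|u\|_\infty\ll M^{d/4}\|u\|_4$. Now fix $H$ and write $P=P_H$. Let $\nu$ be the number of $k$ with $0<|k|\leq2M$ and $\|k\cdot\alpha\|\leq1/(2H)$. Then $\E\nu\ll M^d/H$. The polynomial $P^2$ has at most $\nu+1$ frequencies, and $P=0$ if $\nu=0$. Therefore
\[
\E\|P\|_\infty\ll\E\bigl(\nu^{1/4}\|P\|_4\bigr)\ll(M^d/H)^{1/4}\bigl(\E\|P\|_4^2\bigr)^{1/2}.
\]
By \eqref{eq:smooth}, it remains to prove that
\begin{equation}\label{eq:goal}
\E\|P\|_4^2\ll(H\mathcal E)^{1/2}.
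\end{equation}

\subsubsection*{Removing the largest line}
The expectation of $\|P\|_4^4$ can be too large, because of rare resonances along one line. Put
\[
Y_v=\|P_v\|_4^2,\qquad Y^*=\max_vY_v,\qquad\sigma=\sum_v\E Y_v,\qquad Q=\|P\|_4^4-\sum_vY_v^2.
\]
Since $P_v$ is the average of the translates of $P$ by the subtorus $\{y:v\cdot y=0\}$, we have $Y^*\leq\|P\|_4^2$. Also $Y_v^2\leq Y_vY^*$. It follows that
\[
0\leq\|P\|_4^4-(Y^*)^2\leq Q+\sum_{v\neq v'}Y_vY_{v'}.
\]
The $Y_v$ are pairwise independent, so the right side has expectation at most $\E Q+\sigma^2$. Consequently
\begin{equation}\label{eq:remove}
\E\|P\|_4^2\leq\sigma+(\E Q+\sigma^2)^{1/2}.
\end{equation}

\subsubsection*{Estimate of $\E Q$}
Expanding the fourth power and integrating in $y$ and $\alpha$ gives
\[
\E Q=\sum_{\substack{k_1+\dots+k_4=0\\\text{not all parallel}}}\ \prod_i\widehat u(k_i)\sum_{\substack{\mathbf n\in\Z^4\\\sum n_ik_i=0}}\ \prod_i\widehat w(n_i/H).
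\]
The terms with $n_1=\dots=n_4$ add up to
\[
\sum_n\widehat w(n/H)^4\cdot\Bigl(\|u\|_4^4-\sum_v\|u_v\|_4^4\Bigr),
\]
which is bounded above by $O(H\|u\|_4^4)$. For any other class $\mathbf n$ we have
\[
\sum_{t\in\Z}\prod_i|\widehat w((n_i+t)/H)|\ll H(1+\operatorname{diam}\mathbf n/H)^{-3}.
\]
So these classes contribute $O(H\sum_r8^{-r}W_u(2^rH))$. As $H\leq\ell$, we conclude that $\E Q$ is bounded above by $O(H\mathcal E)$.

\subsubsection*{Estimate of $\sigma$}
Fix $v$ and put $c_j=\widehat u(jv)Hw_H(jv\cdot\alpha)$. Then $Y_v=\|c*c\|_2\leq\|c\|_1\|c\|_2$, and $\E\|c\|_2^2\ll H\|u_v\|_2^2$. For nonzero $j,j'$,
\[
\int_\T H^2w_H(j\theta)w_H(j'\theta)\,d\theta=\sum_{nj+n'j'=0}\widehat w(n/H)\widehat w(n'/H)\ll1+\frac{H\gcd(j,j')}{\max(|j|,|j'|)}.
\]
The sum of this bound over $0<|j'|\leq M$ is $O(M+H\tau(|j|)\log M)$. Hence $\E\|c\|_1^2\ll(M+H\log M)T(u_v)$. By the Cauchy--Schwarz inequality and summation over $v$,
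\[
\sigma\ll(H(M+H\log M))^{1/2}T(u)\leq(H\mathcal E)^{1/2}.
\]
Together with \eqref{eq:remove}, this proves \eqref{eq:goal} and the proposition.\qed

\subsection{Counting additive quadruples}

\begin{lem}\label{lem:count}
Let $H\geq1$.
\begin{enumerate}
\item[(i)] If $|\widehat u|\leq\lambda$, then $T(u)\ll\lambda^2M^d$ and $W_u(H)\ll\lambda^4M^{2d}H\log(2H)$.
\item[(ii)] Suppose that $u$ has spectrum in $M/4\leq|k|\leq M$ and that
\begin{equation}\label{eq:sublattice}
\sum_{k\in s\Z^d}|\widehat u(k)|^2\ll(sM)^{-1}\qquad(1\leq s\leq M).
\end{equation}
Then $T(u)\ll M^{\eps-1}$ and $W_u(H)\ll HM^{-2}(HM)^\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
The bounds for $T(u)$ follow from $\sum_{0<|k|\leq M}\tau(\gcd(k))\ll\sum_s(M/s)^d\ll M^d$ and from the divisor bound. In estimating $W_u$ we represent $\mathbf n$ with $n_4=0$.

(i) Write $(n_1,n_2,n_3)$ as a positive multiple of a primitive $m\in\Z^3$. Each $m$ arises $O(H/|m|)$ times, and $|m|\ll H$. The matrix with columns $k_1,k_2,k_3$ has rank at least two, and its $d$ rows are vectors of length $O(M)$ in the lattice $m^\perp\cap\Z^3$. This lattice has rank two and covolume $|m|$. If it contains two independent vectors of length $O(M)$, then it has $O(M^2/|m|)$ vectors of length $O(M)$. The number of terms in $W_u(H)$ is therefore
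\[
\ll\sum_{0<|m|\ll H}\frac H{|m|}\Bigl(\frac{M^2}{|m|}\Bigr)^d\ll M^{2d}H\log(2H).
\]

(ii) No three of the $k_i$ are parallel, since otherwise all four would be. So they can be split into two pairs of nonparallel vectors. By symmetry and the inequality $2ab\leq a^2+b^2$,
\[
W_u(H)\ll\sum_{k_1\nparallel k_2}|\widehat u(k_1)|^2|\widehat u(k_2)|^2\,\omega(k_1,k_2),
\]
where $\omega(k_1,k_2)$ counts the possible $(\mathbf n,k_3,k_4)$. As $k_1,k_2$ are independent, $n_3\neq0$. Thus $\mathbf n$ determines $k_3$ and $k_4$. With $q=|n_3|\leq H$ we have
\[
n_1k_1+n_2k_2\equiv0\pmod q,\qquad|n_1k_1+n_2k_2|\leq qM.
\]
Let $s_1\mid s_2$ be the elementary divisors of the matrix $(k_1,k_2)$. Then $k_1,k_2\in s_1\Z^d$ and $s_2\leq M^2$. The congruence has $\gcd(q,s_1)\gcd(q,s_2)$ solutions modulo $q$. For each $n_2\in[-H,H]$, the inequality confines $n_1$ to an interval of length $8q$. Hence
\[
\omega(k_1,k_2)\ll\sum_{q\leq H}\frac Hq\,s_1\gcd(q,s_2)\ll s_1H\tau(s_2)\log(2H)\ll s_1H(HM)^{\eps/2}.
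\]
Summing according to the value of $s_1$ and using \eqref{eq:sublattice}, we get
\[
W_u(H)\ll H(HM)^{\eps/2}\sum_{s\leq M}s\,(sM)^{-2}\ll HM^{-2}(HM)^\eps.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref*{thm:main}}

Fix a smooth, radially decreasing function $\chi:\R^d\to[0,1]$ which equals $1$ for $|\xi|\leq\frac12$ and $0$ for $|\xi|\geq1$. Let $\Pi_M$ be the Fourier multiplier with symbol $\chi(k/M)$. These operators are uniformly bounded on $L^\infty(\T^d)$.

\subsection{Convergence case}

This case rests on the following maximal inequality.

\begin{prop}\label{prop:max}
Let $\Omega$ have finite perimeter. Let $N$ be a large power of two and $\Lambda=\log N$. Then for $b\geq a_N\Lambda^{1/2}$,
\[
\PP\Bigl(\max_{n\leq N}|S_nf|>b\Bigr)\ll\rho_N(b)+\Lambda^{-2}.
\]
\end{prop}

\begin{proof}[Proof of the convergence case, assuming Proposition \ref{prop:max}]
Since $\varphi$ is increasing and the series converges, $\varphi(t)\gg t^{1/p}$, where $1/p>\frac12$. So for fixed $\eta>0$ and all large $i$, the proposition applies with $N=2^i$ and $b=\eta a_N\varphi(\log(N/2))$. The resulting probabilities are summable in $i$. By the Borel--Cantelli lemma, the upper limit in \eqref{eq:main} is almost surely at most $2\eta$. Let $\eta\to0$.
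\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:max}]
Put $R=N^{1/d}$, so that $a_N=R^{(d-1)/2}=(N/R)^{1/2}$. Let $M_0=R\Lambda^{-18}$ and $M_1=R\Lambda^{18}$, and decompose $f$ into dominated functions:
\[
f=\Pi_{M_0}f+g+h,\qquad g=\Pi_{M_1}f-\Pi_{M_0}f,\qquad h=f-\Pi_{M_1}f.
\]
We call a nonnegative random variable \emph{negligible} if its expectation is $O(a_N\Lambda^{-2})$. By Markov's inequality such variables may be ignored.

\emph{Step 1: low and high frequencies.} By \eqref{eq:trivial} and \eqref{eq:l1}, $U_N(\Pi_{M_0}f)$ is negligible. For $G\leq\Lambda^{24}$, Lemma \ref{lem:RM} and \eqref{eq:besov} give
\[
\E\max_{n\leq N}|S_nh^G|\ll\Lambda G^{1/4}(N/M_1)^{1/2}=a_N\Lambda^{-8}G^{1/4}.
\]
For $G>\Lambda^{24}$, put $V=RG^{-1/4}$. We apply \eqref{eq:trivial} and \eqref{eq:l1} to the lines with $|v|\leq V$, and Lemma \ref{lem:RM} and \eqref{eq:besov} to the others. This gives
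\[
\E\max_{n\leq N}|S_nh^G|\ll\Lambda V^{\frac{d-1}2}+\Lambda G^{1/4}\Bigl(\frac N{GV}\Bigr)^{1/2}\ll a_N\Lambda G^{-1/8}.
\]
Summing over $G$ shows that $\max_{n\leq N}|S_nh|$ is negligible.

\emph{Step 2: short sums of $g$.} Let $\ell$ be the largest power of two not exceeding $N\Lambda^{-C}$. We claim that $U_\ell g$ is negligible for a suitable constant $C=C(d)$.

Note that $\|g\|_\infty\ll1$ and $\|g\|_2^2\ll1/M_0$. Let $\lambda=R^{-(d+1)/2}\Lambda^A$, where $A$ is a constant. Write $g=g'+g''$, where $g'$ consists of the terms with $|\widehat g(k)|>\lambda$. For large $N$,
\[
\|\widehat{g'}\|_1\leq\|g\|_2^2/\lambda\ll a_N\Lambda^{18-A},\qquad
\|g''\|_4^4\leq(\|g\|_\infty+\|\widehat{g'}\|_1)^2\|g\|_2^2\ll R^{d-2}\Lambda^{54-2A}.
\]
Apply \eqref{eq:trivial} to $g'$. Apply Proposition \ref{prop:unif} and Lemma \ref{lem:count}(i) to $g''$, with $M=M_1\leq\ell$. We obtain
\begin{align*}
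\E\,U_\ell g&\ll a_N\Lambda^{19-A}+\Lambda^2\bigl(M_1^{d/4}\|g''\|_4+\lambda M_1^{3d/4}\ell^{1/4}\bigr)\\
&\ll a_N\Lambda^{C_0}\bigl(\Lambda^{-A/2}+\Lambda^{A-C/4}\bigr),
\end{align*}
where $C_0$ depends only on $d$. Choosing first $A$ and then $C$ large proves the claim.

\emph{Step 3: a sparse grid of times.} For $n\in\mathcal N:=\{0,\ell,2\ell,\dots,N\}$, put
\[
\widetilde S_nu=\frac1\ell\sum_{i=0}^{\ell-1}(S_{n+i}u-S_iu).
\]
Then $\max_{n\leq N}|S_ng|\leq\max_{n\in\mathcal N}|\widetilde S_ng|+3U_\ell g$, and $\log\#\mathcal N\ll\log\Lambda$.

Let $g^\sharp=\sum_{|v|>R}g_v$. Applying Lemma \ref{lem:RM} for each $i$ and $G$ gives
\[
\Bigl\|\max_{n\in\mathcal N}|\widetilde S_ng^\sharp|\Bigr\|_2\ll\log\Lambda\sum_GG^{1/4}\Bigl(\frac N{GR}\Bigr)^{1/2}\ll a_N\log\Lambda.
\]
So this maximum exceeds $b/4$ with probability $O((a_N/b)^2\log^2\Lambda)$. This is $O(\rho_N(b))$, because $p<2$ and $b\geq a_N\Lambda^{1/2}$.

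For $|v|\leq R$ put $Z_v=\max_{n\in\mathcal N}|\widetilde S_ng_v|$. The sum $\widetilde S_n$ attaches to the frequency $k$ a factor of modulus at most $\min(N,\|\theta\|^{-1},\ell^{-1}\|\theta\|^{-2})$, where $\theta=k\cdot\alpha$. This function has integral $O(\log\Lambda)$. Since $g$ has spectrum in $|k|\leq M_1$, \eqref{eq:l1} gives
\[
\sum_{|v|\leq R}\E Z_v\ll\log\Lambda\sum_G\min(R,M_1/G)^{\frac{d-1}2}\ll a_N\log^2\Lambda.
\]
For large $N$ this sum is at most $b/8$. The $Z_v$ are pairwise independent, and $Z_v\leq2\max_{n\leq2N}|S_ng_v|$. So Proposition \ref{prop:lines}(i) gives $\sum_v\PP(Z_v>t)\ll\rho_N(t)$ for all $t>0$. Truncating at $b$ and using Chebyshev's inequality, we conclude that
\[
\PP\Bigl(\sum_{|v|\leq R}Z_v>\frac b4\Bigr)\leq\sum_v\PP(Z_v>b)+\frac{64}{b^2}\sum_v\E Z_v^2\one_{Z_v\leq b}\ll\rho_N(b).\qedhere
\]
\end{proof}

\subsection{Divergence case}

If $\varphi$ is bounded we may replace it by $(1+t)^{1/p}$, so we assume that $\varphi\to\infty$. Multiplying $\varphi$ by a constant preserves divergence. It is therefore enough to show that almost surely
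\begin{equation}\label{eq:io}
|S_{2^i}f|>b_i:=a_{2^i}\varphi(i\log2)\qquad\text{for infinitely many }i.
\end{equation}
Put $\rho_i=\varphi(i\log2)^{-p}$. Then $\rho_i\leq1$, $\rho_i\to0$ and $\sum_i\rho_i=\infty$. With $c$ as in Proposition \ref{prop:lines}(ii), define $M_i$ by $c2^iM_i^{-(d+1)/2}=2b_i$. Equivalently,
\begin{equation}\label{eq:Mi}
M_i^d=(c/2)^p\,2^i\rho_i.
\end{equation}

\begin{lem}\label{lem:times}
There is a set $\mathcal G$ of positive integers such that $\sum_{i\in\mathcal G}\rho_i=\infty$, $M_i\to\infty$ along $\mathcal G$, and the intervals $[cM_i,3M_i]$, $i\in\mathcal G$, are pairwise disjoint.
\end{lem}

\begin{proof}
Call $i$ a record if $2^{i/2}\rho_i\geq2^{j/2}\rho_j$ for all $1\leq j\leq i$. If $i$ is the last record not exceeding $j$, then $\rho_j\leq2^{-(j-i)/2}\rho_i$. So the sum of $\rho_i$ over the records diverges. For records $i>j$, \eqref{eq:Mi} gives $M_i^d\geq2^{(i-j)/2}M_j^d$. We may thus take for $\mathcal G$ the records in a suitable residue class to a large modulus.
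\end{proof}

Fix $A\geq1$. For large $i_0$, choose a finite set $I\subset\mathcal G\cap[i_0,\infty)$ with $A\leq\sum_{i\in I}\rho_i\leq A+1$. Let $Z$ be the number of pairs $(i,v)$ with $i\in I$, $v\in\mathcal V_{M_i}$ and $|S_{2^i}f_v|>2b_i$. By Lemma \ref{lem:times}, the sets $\mathcal V_{M_i}$ are disjoint, so $Z$ is a sum of pairwise independent indicators. By Proposition \ref{prop:lines}(ii) and \eqref{eq:Mi}, $\E Z\gg\sum_{i\in I}2^{-i}M_i^d\gg A$. Hence $\PP(Z=0)\leq1/\E Z\ll1/A$.

If $Z>0$ but $|S_{2^i}f|\leq b_i$ for all $i\in I$, then the event of Lemma \ref{lem:jump} occurs with $(N,b)=(2^i,b_i)$ for some $i\in I$. Therefore
\[
\PP\bigl(|S_{2^i}f|\leq b_i\text{ for all }i\geq i_0\bigr)\ll\frac1A+\sum_{i\in I}\rho_i^{1+\gamma}\leq\frac1A+(A+1)\rho_{i_0}^\gamma.
\]
As $i_0\to\infty$, the left side increases to the probability that \eqref{eq:io} fails. This probability is thus $O(1/A)$ for every $A$, and so it is zero. Theorem \ref{thm:main} is proved.\qed

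\section{Proofs of Theorems \ref*{thm:LD} and \ref*{thm:unif}}

\subsection{Large deviations}

Write $X_v=S_Nf_v$ and $\Sigma(b)=\sum_v\PP(|X_v|>b)$. By Proposition \ref{prop:lines}(i), $\Sigma(b)\ll\rho_N(b)$. If $N$ and $N/b$ are large, part (ii) with $M=(cN/b)^{2/(d+1)}$ gives $\Sigma(b)\gg M^d/N\gg\rho_N(b)$. By pairwise independence and Bonferroni's inequality, $\PP(\sup_v|X_v|>b)=\Sigma(b)+O(\rho_N(b)^2)$. Lemma \ref{lem:jump} now shows that, for $0<\eta<1$ and $\rho_N(b)\leq1$,
\begin{equation}\label{eq:sandwich}
\Sigma((1+\eta)b)-O_\eta(\rho_N(b)^{1+\gamma})\leq\PP(|S_Nf|>b)\leq\Sigma((1-\eta)b)+O_\eta(\rho_N(b)^{1+\gamma}).
\end{equation}
Taking $\eta=\frac12$ proves Theorem \ref{thm:LD}(i).

For part (ii), let $x$ also be uniformly distributed, and let $\PP$ and $\E$ refer to $(\alpha,x)$. All limits are taken as $b/a_N\to\infty$ and $b/N\to0$. The bounds above are uniform in $x$. So it suffices to prove that
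\begin{equation}\label{eq:limit}
\rho_N(b)^{-1}\sum_v\PP(|X_v|>b)\quad\text{converges}.
\end{equation}
The limit is then positive and finite, and we conclude by integrating \eqref{eq:sandwich} in $x$ and letting $\eta\to0$. Fix a Lipschitz function $\psi:\R\to[0,1]$ that vanishes near $0$.

\subsubsection*{A single line}
For $c\in\ell^2(\Z\setminus\{0\})$ with $c_{-j}=\overline{c_j}$, put
\[
F_N^c(\theta,y)=\frac1N\sum_jc_jK_N(j\theta)e(jy),\qquad I_N(c)=N\int_{\T^2}\psi(F_N^c)\,d\theta\,dy.
\]
We have $\|F_N^c\|_2^2=\|c\|_2^2/N$ and $|\psi(s)-\psi(t)|\ll_\psi|s-t|(|s|+|t|)$. Hence, uniformly in $N$,
\begin{equation}\label{eq:equicont}
|I_N(c)-I_N(c')|\ll_\psi\|c-c'\|_2(\|c\|_2+\|c'\|_2).
\end{equation}
Suppose that $c$ has finite support. Then $\psi(F_N^c)=0$ unless $\theta=r+z/N$, where $r$ lies in a fixed finite set of rationals and $z$ is bounded. For such $\theta$, the quantity $K_N(j\theta)/N$ tends uniformly to $\one_{jr\in\Z}\int_0^1e(jzt)\,dt$. So $I_N(c)$ converges. By \eqref{eq:equicont}, $I_N$ converges to a continuous function $I$, uniformly on compact sets of sequences.

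\subsubsection*{Summation over the lines}
Let $h$ be the support function of $\Omega$, and let $\varpi(\xi)=h(\xi)+h(-\xi)$. Herz's formula \cite{Herz} states that
\[
\widehat{\one_\Omega}(k)=A(k)e(-h(k))+\overline{A(-k)}\,e(h(-k))+O(|k|^{-\frac{d+3}2}),
\]
where $A$ is continuous on $\R^d\setminus\{0\}$ and positively homogeneous of degree $-\frac{d+1}2$. Define sequences $\Gamma(\xi,t)$, depending continuously on $(\xi,t)\in(\R^d\setminus\{0\})\times\T$, by
\[
\Gamma(\xi,t)_j=\overline{\Gamma(\xi,t)_{-j}}=j^{-\frac{d+1}2}\bigl(A(\xi)+\overline{A(-\xi)}\,e(jt)\bigr)\qquad(j\geq1).
\]
Let $V=(N/b)^{2/(d+1)}$, which tends to infinity. Then $X_v/b=F_N^c(v\cdot\alpha,v\cdot x-h(v))$, with $c_j=V^{(d+1)/2}\widehat{\one_\Omega}(jv)e(jh(v))$. For fixed $\delta>0$ and $\delta<|v|/V<1/\delta$, we have $\|c-\Gamma(v/V,\varpi(v))\|_2\ll_\delta1/V$. So, uniformly in this range,
\begin{equation}\label{eq:oneline}
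N\,\E\psi(X_v/b)=I\bigl(\Gamma(v/V,\varpi(v))\bigr)+o(1).
\end{equation}

The Hessian of $\varpi$ is positive semidefinite of rank $d-1$. Thus every nonzero point lies in an open cube $\mathcal C$ on which some derivative $\partial_i^2\varpi$ is $\asymp1$. On $V\mathcal C$ this derivative is $\asymp1/V$. Van der Corput's second derivative test in the $i$-th coordinate gives
\[
\sum_{k\in\Z^d\cap V\mathcal C'}e(m\varpi(k))\ll_{m,\mathcal C}V^{d-1/2}
\]
for every box $\mathcal C'\subset\mathcal C$ and every integer $m\neq0$. By M\"obius inversion, the homogeneity of $\varpi$ and the convergence of $\sum s^{-d}$, the same sum over primitive $k$ is $o(V^d)$. By Weyl's criterion the points $(v/V,\varpi(v))$, each with mass $V^{-d}$, therefore equidistribute locally in $\{\xi:\xi_1\geq0,\ \xi\neq0\}\times\T$ with density $1/\zeta(d)$.

We now sum \eqref{eq:oneline} over $v$, bound the remaining $v$ by \eqref{eq:tails}, and let $\delta\to0$. Since $\rho_N(b)=V^d/N$, we obtain
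\[
\rho_N(b)^{-1}\sum_v\E\psi(X_v/b)\longrightarrow L(\psi):=\frac1{\zeta(d)}\int_{\xi_1>0}\int_\T I(\Gamma(\xi,t))\,dt\,d\xi<\infty.
\]
Choose $\psi$ with $\one_{|s|>1+\eta}\leq\psi(s)\leq\one_{|s|>1}$, and apply this limit with $b$ and with $b/(1+\eta)$. The lower and upper limits in \eqref{eq:limit} then both lie in $[L(\psi),(1+\eta)^pL(\psi)]$. Letting $\eta\to0$ proves \eqref{eq:limit}, and with it Theorem \ref{thm:LD}(ii).\qed

\subsection{Uniformity over translates}

Assume \eqref{eq:mink}, and put $E_M(y)=(1+M\operatorname{dist}(y,\partial\Omega))^{-2}$. Then
\begin{equation}\label{eq:EM}
\int_{\T^d}E_M\ll M^{-1},\qquad E_M(y+z)\leq(1+M|z|)^2E_M(y).
\end{equation}
Let $N\geq2$ be a power of two and $R=\lceil N^{3/(d+2)}\rceil$. By the approximation theorem of Colzani, Gigante and Travaglini \cite[Section 1]{CGT}, there are real trigonometric polynomials $F^-\leq\one_\Omega\leq F^+$ of degree $R$ with $F^+-F^-\ll E_R$. Hence
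\begin{equation}\label{eq:majorant}
\sup_x\max_{n\leq N}|D_n(\Omega,\alpha,x)|\ll\frac NR+\sum_\pm\sum_MU_N\bigl((\Pi_M-\Pi_{M/2})F^\pm\bigr),
\end{equation}
where $M$ runs over the powers of two with $2\leq M\ll R$.

Let $u=(\Pi_M-\Pi_{M/2})F^\pm$. Its spectrum lies in $M/4\leq|k|\leq M$. The operator $\Pi_M-\Pi_{M/2}$ is convolution with $M^d\Phi(M\,\cdot)$, for a fixed Schwartz function $\Phi$ of integral zero. Since $\one_\Omega$ is constant on the ball of radius $\operatorname{dist}(y,\partial\Omega)$ about $y$, the image of $\one_\Omega$ is $O(E_M)$. The same holds for the image of $F^\pm-\one_\Omega=O(E_M)$, by \eqref{eq:EM}. Thus $|u|\ll E_M$, and $\|u\|_1+\|u\|_4^4\ll1/M$.

We next verify \eqref{eq:sublattice}. For $1\leq s\leq M$, the part of $u$ with frequencies in $s\Z^d$ is
\[
u_{[s]}(y)=s^{-d}\sum_{t\in(\Z/s\Z)^d}u(y+t/s).
\]
We have $E_M\leq E_s$, and $E_s$ varies by a bounded factor on cubes of side $1/s$. So $\|u_{[s]}\|_\infty\ll\int E_s\ll1/s$, and $\|u_{[s]}\|_2^2\leq\|u_{[s]}\|_\infty\|u\|_1\ll(sM)^{-1}$, as required.

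Proposition \ref{prop:unif} with $\ell=N$ and Lemma \ref{lem:count}(ii) now give
\[
\E\,U_Nu\ll N^\eps M^{d/4}\Bigl(\frac1M+\frac N{M^2}\Bigr)^{1/4}\ll N^{\frac14+\eps}R^{\frac{d-2}4}\ll N^{\frac{d-1}{d+2}+\eps}.
\]
Also $N/R\leq N^{(d-1)/(d+2)}$. So the right side of \eqref{eq:majorant} has expectation $O(N^{\frac{d-1}{d+2}+2\eps})$. By Markov's inequality and the Borel--Cantelli lemma, it is almost surely at most $N^{\frac{d-1}{d+2}+3\eps}$ for all large powers of two $N$. Letting $\eps\to0$ along a sequence proves Theorem \ref{thm:unif}.\qed

\end{document}
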